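\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\e{\varepsilon}\def\l{\lambda}\def\s{\sigma}\def\k{\kappa}
\def\N{\mathcal N}\def\D{\mathcal D}
\newcommand{\Def}[1]{\medskip\noindent{\sc #1:}}
\newcommand{\Step}[1]{\medskip\noindent{\sc Step #1.}}

\title[The Bernoulli property of the Toda lattice]{The Bernoulli property of the infinite Toda lattice in thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the time evolution of the infinite Toda lattice is a Bernoulli flow with respect to thermal equilibrium, at every temperature and every pressure. The proof decouples the past and the future of one site at a polynomial rate.
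\end{abstract}
\maketitle

\section{Introduction and statement of main results}

\subsection*{Introduction}
An infinite integrable system can have strong ergodic properties, because what is observed at one place is carried away and replaced. Volkovysskii and Sinai showed this for the ideal gas \cite{VS}, and Lanford and Lebowitz for harmonic crystals \cite{LL}. Sinai proved the K property for hard rods \cite{Si}. Aizenman, Goldstein and Lebowitz proved that hard rods are Bernoulli when the effective velocities of the pulses are bounded away from zero \cite{AGL}. In discrete time, Croydon, Kato, Sasada and Tsujimoto proved ergodicity for the box--ball system, whose solitons all travel in one direction \cite{CKST}.

The Toda lattice is the standard example of an integrable anharmonic chain. Doyon and Spohn described its equilibrium dynamics as that of a gas of quasiparticles \cite{Do,Sp}. Aggarwal gave a rigorous definition of the quasiparticles, and proved a scattering relation and a law of large numbers for their trajectories \cite{Ag1,Ag2}. These results locate the quasiparticles up to errors which grow with time, and they do not determine the ergodic properties of the flow. We know of no published proof that the flow is ergodic.

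Here we prove that it is Bernoulli. The effective velocities of the Toda lattice accumulate at zero, so we are in the situation excluded in \cite{AGL}: on every time scale, there can be quasiparticles which visit the origin both in the past and in the future.

\subsection*{Basic definitions}
We use Flaschka's variables $a_n=e^{-(q_{n+1}-q_n)/2}$ and $b_n=-p_n$, $n\in\Z$.

\Def{Toda lattice} The system of equations
\begin{equation}\label{toda}
\dot a_n=\tfrac12a_n(b_{n+1}-b_n),\qquad \dot b_n=a_n^2-a_{n-1}^2 .
\end{equation}
Its \emph{Jacobi matrix} has entries $J_{nn}=b_n$ and $J_{n,n+1}=J_{n+1,n}=a_n$.

\Def{Thermal equilibrium} Given $\beta,\theta>0$ and $u\in\R$, the measure $\P_{\beta,\theta,u}$ makes all the variables independent, with $b_n$ Gaussian of mean $u$ and variance $1/\beta$, and $a_n^2$ Gamma distributed with shape $\theta$ and rate $\beta$. The temperature is $1/\beta$ and the pressure is $\theta/\beta$.

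\Def{Toda flow} The measurable flow $\{S^t\}$ which preserves $\P_{\beta,\theta,u}$ and whose orbits solve \eqref{toda}. It is the limit of the periodic chains, see \cite{LLL,Ag1}. We use nothing about it except invariance and \eqref{toda}.

\Def{Bernoulli flow} A flow such that $S^t$ is isomorphic to the shift of an i.i.d.\ sequence for every $t\neq0$. Infinite entropy is allowed.

\subsection*{Main results}

\begin{thm}\label{main}
For all $\beta,\theta>0$ and $u\in\R$, the Toda flow is Bernoulli with respect to $\P_{\beta,\theta,u}$.
\end{thm}

\begin{cor}
The Toda flow is ergodic, mixing of all orders, and has countable Lebesgue spectrum. If $\P'\ll\P_{\beta,\theta,u}$ is a probability measure and $\varphi$ is bounded and measurable, then $\int\varphi\circ S^t\,d\P'\to\int\varphi\,d\P_{\beta,\theta,u}$ as $|t|\to\infty$.
\end{cor}

\begin{proof}
Bernoulli flows have the first three properties. The last one is mixing, applied to $\varphi$ and to the density of $\P'$.
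\end{proof}

We do not compute the entropy. Theorem \ref{main} is deduced from a quantitative statement about the process
$$
Y(t):=\bigl(a_{-1}(t)^2,\,b_0(t)\bigr).
$$

\begin{thm}\label{decouple}
There is $c>0$ with the following property. For every large $T$ there are \emph{independent} processes $Y^-,Y^+$ on an extension of the probability space, and a set $\mathcal E\subset[0,T]$ made of at most $T^{0.07}$ intervals of total length at most $2T^{0.99}$, such that
\begin{align*}
\P\bigl[|Y(t)-Y^-(t)|>e^{-T^c}\bigr]&\le T^{-c}\quad\text{for all }t\in[-T,0],\\
\P\bigl[|Y(t)-Y^+(t)|>e^{-T^c}\bigr]&\le T^{-c}\quad\text{for all }t\in[0,T]\setminus\mathcal E.
\end{align*}
\end{thm}

\subsection*{Methodology}
Cut the lattice at the origin. The spectral measures of the two halves are given by Poisson processes, as a consequence of \cite{DE}. Moser's solution of the finite chain \cite{Mo} then expresses $Y(t)$ through sums over subsets of a Poisson cloud of solitons. We study these sums near their largest term, as Lax and Levermore \cite{LaL} and Deift and McLaughlin \cite{DM} did for deterministic data. The largest term records which solitons have crossed the origin. We locate it using the linear integral equation for effective velocities, known from \cite{Do,Sp,Ag2}.

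The past is essentially a function of the solitons which are leaving the origin or are close to it. We call them the background. The future also depends on the background, because each soliton which crosses the origin changes the phases of all the others, and slow background solitons keep crossing. However, during most of the time intervals of length $T^{0.94}$ none of them crosses. On such an interval the background only translates the incoming solitons and shifts the index of the observed site. Both effects can be absorbed by a change of the incoming cloud which is small in total variation.

Part 1 reduces the lattice to a gas of solitons. Part 2 proves the decoupling and the Bernoulli property.

\subsection*{Conventions}
The maps $b\mapsto b+u$ and $(a,b,t)\mapsto(ra,rb,t/r)$ preserve \eqref{toda}, so we assume that $\beta=1$ and $u=0$. We fix $\theta$. The parameter $T$ is large, $\e>0$ is small, and
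$$
L:=T^{\e},\qquad \Lambda:=[-L,L],\qquad R:=T^{0.38}.
$$
Constants $C,c>0$ may depend on $\theta$ and $\e$. An event holds \emph{with high probability} (w.h.p.) if its probability is $1-O(T^{-c})$. We write $A\lesssim B$ if $|A|\le T^{k\e}B$ for all large $T$, where $k$ is an \emph{absolute} constant. This symbol is used finitely many times, and $\e$ is fixed so small that $k\e<10^{-4}$ every time. No exponent has been optimized.

\vspace{.5cm}
\noindent{\bf\large Part 1. The Lattice as a Gas of Solitons}

\section{The spectral measure of half a lattice}

\subsection*{Review of known results}
Let
\begin{equation}\label{nu}
\nu(\l):=\frac{\Gamma(\theta)}{\sqrt{2\pi}}\,e^{-\l^2/2}\,\Bigl|\int_0^\infty s^{\theta-1}e^{-s^2/2+i\l s}\,ds\Bigr|^{-2}.
\end{equation}
We also write $\nu$ for the measure $\nu(\l)d\l$.

\begin{thm}\label{known}
Let $J_N$ be the $N\times N$ Jacobi matrix with independent entries, where $b_k$ is standard Gaussian and $a_k^2$ is Gamma with shape $\theta(N-k)/N$ and rate $1$. Let $\sum_j\rho_j\delta_{\l_j}$ be its spectral measure at the first site.
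\begin{enumerate}[$(1)$]
\item {\rm\cite{DE}} The vector $(\rho_j)$ is independent of $(\l_j)$, and has the Dirichlet distribution with all parameters equal to $\theta/N$.
\item {\rm\cite{ABG,DS,Sp}} $\frac\theta N\sum_j\delta_{\l_j}\to\nu$ weakly, in probability, and
\begin{equation}\label{tba}
\log\nu(\l)=-\tfrac12\l^2+2\int\log|\l-v|\,\nu(v)\,dv+\mathrm{const}.
\end{equation}
\end{enumerate}
\end{thm}

\subsection*{The velocity function}
Let $\k:=-\nu'/\nu$.

\begin{lem}\label{kappa}
The function $\nu$ is even, and $0<\nu(\l)\le Ce^{-c\l^2}$. The function $\k$ is odd and increasing, $c\l\le\k(\l)\le\l$ for $\l\ge0$, and
\begin{equation}\label{dress}
\k(\l)=\l+2\int\log|\l-v|\,\k(v)\nu(v)\,dv.
\end{equation}
\end{lem}

\begin{proof}
Write the squared modulus in \eqref{nu} as a double integral over $s,s'>0$, and substitute $v=s-s'$, $p=ss'$. It becomes
$$
\int_\R\int_0^\infty p^{\theta-1}e^{-p}\,e^{-v^2/2+i\l v}\,(v^2+4p)^{-1/2}\,dp\,dv .
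$$
Insert $(v^2+4p)^{-1/2}=\pi^{-1/2}\int_0^\infty r^{-1/2}e^{-r(v^2+4p)}dr$ and integrate over $p$ and $v$:
$$
\frac1{\nu(\l)}=2\sqrt\pi\int_0^\infty r^{-1/2}(1+2r)^{-1/2}(1+4r)^{-\theta}\exp\Bigl(\frac{r\l^2}{1+2r}\Bigr)dr .
$$
This gives the bounds on $\nu$. It also shows that $\k(\l)/\l$ is the mean of $\frac{2r}{1+2r}\in(0,1)$ for the probability measure proportional to the integrand. This mean increases with $\l^2$, which gives the properties of $\k$. Differentiating \eqref{tba}, with the derivative of the convolution placed on $\nu$, gives \eqref{dress}.
\end{proof}

\subsection*{Poisson coordinates}
Let $m_+$ be $a_0^2$ times the spectral measure at the site $1$ of the restriction of $J$ to $\{1,2,\ldots\}$. Let $m_-$ be $a_{-1}^2$ times the spectral measure at the site $-1$ of its restriction to $\{-1,-2,\ldots\}$. Both moment problems are a.s.\ determinate, by Carleman's criterion. Clearly $m_+,m_-,b_0$ are independent. The next fact is known, see \cite{NTT}. We include the proof.

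\begin{prop}\label{poisson}
Each of $m_\pm$ has the form $\sum_iw_i\delta_{\mu_i}$, where $\{(\mu_i,w_i)\}$ is a Poisson process with intensity $\nu(d\mu)\,e^{-w}dw/w$.
\end{prop}

\begin{proof}
Couple the matrices $J_N$ so that each entry converges a.s.\ to the corresponding entry of the right half of $J$, independently of $a_0$. The moments of $m_N:=a_0^2\sum\rho_j\delta_{\l_j}$ converge to those of $m_+$, so $m_N\to m_+$ weakly. By Theorem \ref{known}(1), the variables $a_0^2\rho_j$ are independent Gamma variables of shape $\theta/N$, independent of $(\l_j)$. Hence, for bounded continuous $\varphi\ge0$,
$$
\E e^{-\int\varphi\,dm_N}=\E\prod_j(1+\varphi(\l_j))^{-\theta/N}\longrightarrow e^{-\int\log(1+\varphi)\,d\nu}.
$$
This is the required Laplace functional, since $\log(1+\varphi)=\int_0^\infty(1-e^{-\varphi w})e^{-w}\frac{dw}w$. Finally, $m_-$ has the same law as $m_+$.
\end{proof}

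\section{Soliton gases}

\Def{Gas} A finite family $\Gamma$ of \emph{particles} $(\l_j,x_j,\s_j)\in\R\times\R\times\{\pm1\}$ with distinct $\l_j$. A set $F$ of particles has \emph{charge} $\s(F):=\sum_{j\in F}\s_j$ and \emph{weight}
$$
W_t(F):=\prod_{j\in F}e^{\s_j(x_j+t\l_j)}\prod_{\{i,j\}\subset F}|\l_i-\l_j|^{2\s_i\s_j}.
$$

\Def{Output} Let $Z_n(t):=\sum_{\s(F)=n}W_t(F)$. The output of $\Gamma$ at time $t$ is
$$
\Phi_t(\Gamma):=\bigl((\log Z_0)''(t),\ (\log Z_1)'(t)-(\log Z_0)'(t)\bigr).
$$
We put $\Phi_t=0$ if $Z_1=0$. Adding a constant to all the $x_j$ does not change $\Phi_t$.

\begin{lem}\label{moser}
Consider \eqref{toda} on the sites $-k,\ldots,k'$, where $k\ge1$, $k'\ge0$ and $a_{-k-1}=a_{k'}=0$. Let $\sum\rho_j\delta_{\l_j}$ be the spectral measure at the site $-k$ at time zero, and let $I_0$ be any set of $k$ indices. Put $\s_j=-1$ on $I_0$, $\s_j=1$ elsewhere, and
$$
x_j=\log\rho_j+2\sum_{i\in I_0\setminus\{j\}}\log|\l_j-\l_i| .
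$$
Then the output of this gas is $(a_{-1}(t)^2,b_0(t))$.
\end{lem}

\begin{proof}
By Moser's theorem \cite{Mo}, the spectral measure at time $t$ is proportional to $\sum\rho_je^{t\l_j}\delta_{\l_j}$. Let
$$
\tau_n(t):=\sum_{|I|=n}\ \prod_{j\in I}\rho_je^{t\l_j}\prod_{\{i,j\}\subset I}(\l_i-\l_j)^2 .
$$
By Heine's formula, the characteristic polynomial of the first $n\times n$ corner of the Jacobi matrix is the average of $\prod_{j\in I}(z-\l_j)$ with these weights. So the trace of the corner is $(\log\tau_n)'$. Therefore $b_0=(\log\tau_{k+1})'-(\log\tau_k)'$, and \eqref{toda} gives $a_{-1}^2=(\log\tau_k)''$. The term of $I_0\triangle F$, divided by the term of $I_0$, is $W_t(F)$. Thus $Z_n$ is $\tau_{k+n}$ divided by the term of $I_0$, whose logarithm is affine in $t$.
\end{proof}

\subsection*{Locality}
Fix $t$ and a set $F$ of charge zero. The \emph{side} and the \emph{field} of the particle $j$, relative to $F$, are
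$$
s_j:=\begin{cases}\s_j,&j\notin F,\\-\s_j,&j\in F,\end{cases}
\qquad
z_j:=x_j+t\l_j+2\sum_{i\in F\setminus\{j\}}\s_i\log|\l_j-\l_i| .
$$
One should think of $F$ as the set of solitons which have crossed the origin, and of $s_j=1$ as meaning that $j$ is now on the right. For every set $E$, the charge of $F\triangle E$ is $s(E):=\sum_{j\in E}s_j$. Expanding the quadratic form $\log W_t$ gives
\begin{equation}\label{rebase}
\frac{W_t(F\triangle E)}{W_t(F)}=\prod_{j\in E}e^{s_jz_j}\prod_{\{i,j\}\subset E}|\l_i-\l_j|^{2s_is_j}.
\end{equation}

\Def{Tame gas} A gas with at most $T^3$ particles, such that $\l_j\in\Lambda$ for all $j$ and $|\l_i-\l_j|\ge e^{-2L}$ for all $i\ne j$.

\medskip
In a tame gas, for any signs $s_j$ with $s(E)\in\{0,1\}$,
\begin{equation}\label{cauchy}
\prod_{\{i,j\}\subset E}|\l_i-\l_j|^{2s_is_j}\le(T^3e^{2L})^{2|E|}\le e^{5L|E|}.
\end{equation}
Indeed, the left side is the squared determinant of the Cauchy matrix $\bigl(\frac1{\l_i-\l_j}\bigr)$, where $s_i=1$ and $s_j=-1$, bordered by a column of ones when $s(E)=1$.

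\Def{Frame} A triple $(F,\gamma,\N)$, where $F$ has charge zero, $\gamma\in\R$, and $\N$ is a set of particles, such that:
\begin{enumerate}[(F1)]
\item $s_j(z_j-\gamma)\le-R$ for all $j\notin\N$;
\item $\sum_{j\in\N}\log\bigl(1+e^{5L+s_j(z_j-\gamma)}\bigr)\le R/4$;
\item some $j\in\N$ has $s_j=1$ and $z_j-\gamma\ge-R/4$.
\end{enumerate}

\begin{lem}\label{local}
Suppose that two tame gases have frames at time $t$ with the same data $(\l_j,s_j,z_j-\gamma)_{j\in\N}$. Then their outputs at time $t$ differ by at most $e^{-R/4}$.
\end{lem}

\begin{proof}
For $n=0,1$, let $P_n$ be the probability measure on $\{E:s(E)=n\}$ proportional to \eqref{rebase}. Replacing $z_j$ by $z_j-\gamma$ does not change $P_n$. Let $V(E):=\sum_{j\in E}s_j\l_j$, so that $|V|\le T^3L$. Then
$$
\Phi_t=\bigl(\mathrm{Var}_{P_0}V,\ \E_{P_1}V-\E_{P_0}V\bigr).
$$
By \eqref{cauchy}, (F1) and (F2), the sets $E\not\subset\N$ have total weight at most
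$$
e^{R/4}\bigl[(1+e^{5L-R})^{T^3}-1\bigr]\le2T^3e^{5L-3R/4}.
$$
The sets $E\subset\N$ have total weight at least $e^{-R/4}$: use $E=\varnothing$ when $n=0$, and (F3) when $n=1$. So conditioning on $E\subset\N$ changes $P_n$ by at most $e^{-R/3}$ in total variation. The conditioned measures are the same for the two gases.
\end{proof}

\section{Approximation by a Poisson gas}

Let $\Omega:=\Lambda\times\{y\in\R:L\le|y|\le T^2\}$, with the measure $\nu(d\l)\,dy$.

\Def{Core} A pair $\mathcal C$ consisting of a gas and a real function $e(\l,\s)$.

\Def{The gas $\Gamma(\mathcal C,\omega)$} Given a finite set $\omega\subset\Omega$, this gas consists of the \emph{core particles}, together with one \emph{outer particle} for each $(\l_j,y_j)\in\omega$, which has
$$
\s_j:=-\mathrm{sgn}(y_j),\qquad x_j:=y_j+e(\l_j,\s_j).
$$
For core particles we put $y_j:=0$.

\begin{prop}\label{approx}
On an extension of the probability space there are a random core $\mathcal C$, and a Poisson process $\omega$ on $\Omega$ independent of $\mathcal C$, such that w.h.p.:
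\begin{enumerate}[$(1)$]
\item $\Gamma(\mathcal C,\omega)$ is tame, and $x_j-y_j\lesssim1$ for all its particles.
\item There are $\lesssim1$ core particles, and all of them have $|\l_j|>T^{-0.4}$.
\item $|Y(t)-\Phi_t(\Gamma(\mathcal C,\omega))|\le e^{-L/4}$ for all $|t|\le T$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde m_\pm$ be obtained from $m_\pm$ by discarding the atoms with $w_i<e^{-T^2}$. The triple $(\tilde m_-,b_0,\tilde m_+)$ defines a finite Jacobi matrix $\tilde J$. By Proposition \ref{poisson}, w.h.p.\ at most $CT^2$ atoms remain, they satisfy $|\mu_i|\le L/2$ and $\sum w_i\le L$, and $|b_0|\le L/2$. In a basis which diagonalizes its two halves, $\tilde J$ has diagonal $(b_0,(\mu_i))$, and its only other entries are the $\sqrt{w_i}$ in the row and column of the origin. So $\|\tilde J\|\le L$.

\Step{1} \emph{W.h.p., the finite chain started from $\tilde J$ reproduces $Y(t)$ up to $e^{-T}$, for all $|t|\le T$.}

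\medskip\noindent\emph{Proof.}
Let $n_0:=\lfloor T^{3/2}\rfloor$, and let $p_k$ be the orthonormal polynomials of $m_+$. W.h.p.\ $T^{-C}\le a_n\le L$ and $|b_n|\le L$ for $|n|\le2n_0$. The three term recurrence then gives $|p_k(\l)|\le(T^C(1+|\l|))^{k+1}$ for $k\le n_0$. Also
$$
\E\int(1+|\l|)^{2n_0+3}\,d(m_+-\tilde m_+)\le e^{-T^2}\int(1+|\l|)^{2n_0+3}\,d\nu\le e^{-T^2}T^{Cn_0}.
$$
So w.h.p.\ passing from $m_+$ to $\tilde m_+$ changes the integrals of $1$, $p_kp_l$ and $\l p_kp_l$, for $k,l\le n_0$, by at most $e^{-T^2/2}$. The same holds for $m_-$. By the Gram--Schmidt process, the entries of $J$ and $\tilde J$ with $|n|<n_0$ differ by at most $e^{-T^2/3}$.

The entries of the finite chain are bounded by $\|\tilde J\|\le L$ at all times. By \eqref{toda} and stationarity, $\sup_{0\le t\le1}(a_0(t)+|b_0(t)|)$ has moments of all orders. So w.h.p.\ the entries of the infinite chain are also bounded by $L$, for $|n|\le n_0$ and $|t|\le T$. Let $d_r(t)$ be the largest difference between corresponding entries with $|n|\le r$. For $t\geq0$, \eqref{toda} gives $d_r(t)\le d_r(0)+CL\int_0^td_{r+1}$. Iterating $n_0-2$ times,
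$$
d_1(t)\le e^{-T^2/3+CLT}+2L\frac{(CLT)^{n_0-2}}{(n_0-2)!}\le e^{-2T}.
$$
Negative times are treated in the same way.

\Step{2} \emph{Definition of $\mathcal C$ and $\omega$.}

\medskip
The eigenvalues of $\tilde J$ are the zeros of
$$
f(z):=z-b_0-\sum_i\frac{w_i}{z-\mu_i}.
$$The eigenvector of $\l$ has squared entry $1/f'(\l)$ at the origin. The ratio of its entries at the origin and at the leftmost site is a constant times the characteristic polynomial of the left half, evaluated at $\l$. So the spectral weights at the leftmost site are
\begin{equation}\label{rho}
\rho(\l)=\mathrm{const}\cdot f'(\l)^{-1}\prod_{i\text{ left}}(\l-\mu_i)^{-2}.
\end{equation}

Call an atom \emph{heavy} if $w_i>e^{-L}$, and \emph{light} otherwise. Define $f_0$ like $f$, using only the heavy atoms. Let $P(z):=\prod(z-\mu_i)$, over the heavy left atoms. Let $Q$ be the monic polynomial whose roots are the $\deg P$ smallest zeros of $f_0$. The core particles are the zeros $\l_j$ of $f_0$, with $\s_j=-1$ for the roots of $Q$, $\s_j=1$ for the others, and
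$$
x_j:=-\log f_0'(\l_j)-2\log|P(\l_j)|+2\sum_{i\ne j,\ Q(\l_i)=0}\log|\l_j-\l_i| .
$$
We complete the core with
$$
e(\l,\s):=2\log|Q(\l)/P(\l)|-(1+\s)\log|f_0(\l)|.
$$
A light atom gives the point $(\mu_i,\log w_i)$ if it is on the right, and the point $(\mu_i,-\log w_i)$ if it is on the left. These points form a Poisson process, independent of $\mathcal C$, with intensity $\exp(-e^{-|y|})\nu(d\l)dy$ on $\R\times\{L\le|y|\le T^2\}$. This intensity is within $Ce^{-L}$, in total variation, of the measure on $\Omega$. So w.h.p.\ the process coincides with a Poisson process $\omega$ on $\Omega$ which is independent of $\mathcal C$.

Let $\delta:=T^{-6}$. Since $\nu$ is bounded, w.h.p.\ the $\mu_i$ are $\delta$-separated, the light $\mu_i$ are at distance at least $\delta$ from the zeros of $f_0$, and there are at most $CL$ heavy atoms. W.h.p.\ no heavy $\mu_i$ lies in $[-T^{-0.1},T^{-0.1}]$. In that case $f_0'\lesssim T^{0.2}$ on $[-T^{-0.4},T^{-0.4}]$, and a zero in this interval forces $f_0(0)\lesssim T^{-0.2}$. This has probability $\lesssim T^{-0.2}$, because $b_0$ is Gaussian and independent of the atoms. This proves (2).

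\Step{3} \emph{Location of the eigenvalues.}

\medskip
Write $\approx$ for equality up to a factor $1+O(T^Ce^{-L/3})$. Between consecutive poles, $f_0$ has derivative at least $1$ and exactly one zero.

Let $\mu_j$ be light. Then $\delta\le|f_0(\mu_j)|\le T^C$, and for $|z-\mu_j|\le\delta/2$,
$$
f(z)=f_0(\mu_j)-\frac{w_j}{z-\mu_j}+O\bigl(T^C(|z-\mu_j|+e^{-L})\bigr).
$$
By the intermediate value theorem, $f$ has a zero $\tilde\l_j$ with
\begin{equation}\label{light}
\tilde\l_j-\mu_j\approx\frac{w_j}{f_0(\mu_j)},\qquad
f'(\tilde\l_j)\approx\frac{w_j}{(\tilde\l_j-\mu_j)^2}\approx\frac{f_0(\mu_j)^2}{w_j}.
\end{equation}

Now let $\l_j$ be a zero of $f_0$, and let $r$ be the minimum of $\delta/2$ and its distance to the heavy $\mu_i$. If $r=|\l_j-\mu_i|<\delta/2$, then $f_0(\l_j)=0$ gives $w_i/r\le T^C$, and $rf_0'(\l_j)\ge r+w_i/r\ge2\sqrt{w_i}$. So in all cases
$$
r\ge T^{-C}e^{-L},\qquad rf_0'(\l_j)\ge e^{-L/2}.
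$$
For $|z-\l_j|\le re^{-L/3}$ we have $f_0'(z)\approx f_0'(\l_j)$, while $f-f_0$ and $f'-f_0'$ are $O(T^Ce^{-L})$. Hence $f$ has a zero $\tilde\l_j$ in this interval, and $f'(\tilde\l_j)\approx f_0'(\l_j)$.

By counting, we have found all the zeros of $f$. Any two zeros of $f_0$ are separated by a heavy $\mu_i$. Together with the bounds on $r$, this proves (1). It also shows that $\tilde\l_j-\tilde\l_i\approx\l_j-\l_i$ for all distinct particles of $\Gamma(\mathcal C,\omega)$, and that $\tilde\l_j-\mu_i\approx\l_j-\mu_i$ unless $j$ is the outer particle of the atom $i$.

\Step{4} \emph{Conclusion.}

\medskip
Apply Lemma \ref{moser} to $\tilde J$, with $I_0$ the set of particles which have $\s_j=-1$. This set has one element for each left atom. Use \eqref{rho} without its constant, and call the resulting coordinates $\tilde x_j$. For every light left atom $i\neq j$, the factor $(\tilde\l_j-\tilde\l_i)^2/(\tilde\l_j-\mu_i)^2$ is $\approx1$. So $e^{\tilde x_j}\approx e^{x_j}$ for core particles. By \eqref{light},
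$$
e^{\tilde x_j}\approx\frac{w_j}{f_0(\mu_j)^2}\frac{Q(\mu_j)^2}{P(\mu_j)^2}\quad\text{or}\quad e^{\tilde x_j}\approx\frac1{w_j}\frac{Q(\mu_j)^2}{P(\mu_j)^2}
$$
for a light atom on the right or on the left, respectively. In both cases this is $e^{x_j}$. There are at most $T^3$ particles, so all the weights $W_t(F)$ of the two gases agree in the sense of $\approx$, for $|t|\le T$. The outputs are formed from means and variances of $\sum_{j\in F}\s_j\l_j$ under these weights. They therefore differ by $O(T^Ce^{-L/3})$, and Step 1 gives (3).
\end{proof}

\vspace{.5cm}
\noindent{\bf\large Part 2. Decoupling the Past and the Future}

\section{The largest term}

In this section $\nu$ is restricted to $\Lambda$, the letter $I$ denotes a subinterval of $\Lambda$, and $\|\cdot\|_\infty$ is the supremum norm on $\Lambda$.

\subsection*{Potentials}
For a finite signed measure $m$ on $\Lambda$, let
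$$
\|m\|:=\sup_I|m(I)|,\qquad Um(\l):=2\int\log\max\bigl(|\l-v|,e^{-2L}\bigr)\,m(dv).
$$
The kernel has supremum and total variation $\lesssim1$ on $[-2L,2L]$. Integration by parts gives the first of the bounds
\begin{equation}\label{pot}
\|Um\|_\infty\lesssim\|m\|,\qquad
\sup_{|\l-\l'|\le h}|Um(\l)-Um(\l')|\lesssim\sup_{|I|\le h}|m(I)| .
\end{equation}
The second is the first, applied to the difference of $m$ and a translate of $m$. By \eqref{dress} and the decay of $\nu$,
\begin{equation}\label{dress2}
t\k=t\l+U(t\k\nu)+O(1)\quad\text{on }\Lambda,\text{ for }|t|\le T.
\end{equation}

\begin{lem}\label{solve}
Given a bounded function $\varphi$ on $\Lambda$ and $\alpha\in\R$, there is a unique bounded function $g$ such that $g-U(g\nu)-\varphi$ is constant and $\int g\,d\nu=\alpha$. It depends linearly on $(\varphi,\alpha)$, and $\|g\|_\infty\lesssim\|\varphi\|_\infty+|\alpha|$.
\end{lem}

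\begin{proof}
A compactly supported signed measure with total mass zero and square integrable density has nonnegative logarithmic energy. Truncating the logarithm changes the operator $g\mapsto U(g\nu)$ on $L^2(\nu)$ by $O(e^{-2L})$. So the compression of $g\mapsto g-U(g\nu)$ to the functions of mean zero is self-adjoint and at least $\frac12$. This gives a unique solution in $L^2(\nu)$, with $\|g\|_2\lesssim\|\varphi\|_\infty+|\alpha|$. Since $\|U(g\nu)\|_\infty\lesssim\|g\|_2$, integrating the equation bounds the constant, and then the equation bounds $g$ pointwise.
\end{proof}

\Def{The operator $\D$} $\D m$ is the solution for $\varphi=Um$ and $\alpha=-m(\Lambda)$. It is linear in $m$, and $\|\D m\|_\infty\lesssim\|m\|$.

\subsection*{Regular configurations}
For a function $\varphi$ on $\Lambda$, define the signed measures
$$
N_\varphi:=\sum_{(\l,y)\in\omega}\bigl(1_{[y+\varphi(\l)>0]}-1_{[y>0]}\bigr)\delta_\l,
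\qquad \chi_t:=N_{t\k}-t\k\nu .
$$

\Def{Regular pair} A pair $(\mathcal C,\omega)$ which satisfies parts (1) and (2) of Proposition \ref{approx}, and such that for all $I$, all $|s|,|t|\le T$ and all $|h|\le T^{3/2}$,
\begin{align}
(\chi_t-\chi_s)(I)&\lesssim1+\sqrt{|t-s|\,|I|},\label{D1}\\
(N_{t\k+h}-N_{t\k})(I)-h\nu(I)&\lesssim1+\sqrt{|h|\,|I|}.\label{D2}
\end{align}

\medskip
The pair of Proposition \ref{approx} is regular w.h.p. To see this, split $I$ at zero. Each left side is then, up to sign, the number of points of $\omega$ in a region minus the measure of the region, with an error $O(L)$ from the missing strip $|y|<L$. A Poisson variable with mean $\alpha$ deviates by more than $L(1+\sqrt\alpha)$ with probability $O(e^{-cL})$. A union bound covers all the parameters in a grid of mesh $T^{-10}$. Each remaining region differs from a grid region by a subset of boundedly many grid regions of measure $O(1)$.

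\medskip
Fix a regular pair and $|t|\le T$. Let $F$ maximize $W_t$ among the sets of charge zero. Let $s_j,z_j$ be the sides and fields relative to $F$, and put
$$
\gamma:=\max\{z_j:s_j=1\},\qquad q:=\sum_{j\in F}\s_j\delta_{\l_j},\qquad G(\l):=t\l+Uq(\l)-\gamma .
$$

\begin{prop}\label{front}
With this notation:
\begin{enumerate}[$(1)$]
\item $s_j(z_j-\gamma)\le L$ and $z_j-\gamma-y_j-G(\l_j)\lesssim1$ for every particle $j$.
\item $\|G-t\k\|_\infty\lesssim T^{1/2}$ and $\|G-t\k-\D\chi_t\|_\infty\lesssim T^{3/8}$.
\item Let $\N:=\{j:|z_j-\gamma|\le2R\}$. Then $(F,\gamma,\N)$ is a frame.
\end{enumerate}
\end{prop}

\begin{proof}
If $s_i=1$ and $s_j=-1$, then maximality and \eqref{rebase} with $E=\{i,j\}$ give $z_i-z_j\le2\log|\l_i-\l_j|\le L$. This is the first half of (1). The second half holds because $x_j-y_j\lesssim1$, and because $Uq(\l_j)$ differs from the sum in the definition of $z_j$ only by the term $i=j$, which is $O(L)$.

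Put $g:=G-t\k$ and $D:=\|g\|_\infty$.

\Step{1} $D\lesssim T$.

\medskip\noindent\emph{Proof.}
Since $W_t(F)\ge W_t(\varnothing)=1$, \eqref{cauchy} gives $\sum_{j\in F}|y_j|\lesssim T|F|$. So at least half of the particles of $F$ have $y_j\lesssim T$, and \eqref{D2} gives $|F|\lesssim T$. Hence $\|Uq\|_\infty\lesssim T$. By \eqref{D2} again, there are particles of both signs outside $F$ with $y_j\lesssim T$. Their fields are $\lesssim T$, so $\gamma\lesssim T$ by (1).

\Step{2} \emph{Let $r:=q-N_{t\k}-g\nu$. Then $\|r\|\lesssim T^{3/8}+DT^{-1/4}+D^{1/2}T^{1/8}$.}

\medskip\noindent\emph{Proof.}
By (1), there is $K\lesssim1$ such that $s_j=-1$ when $y_j+G(\l_j)>K$, and $s_j=1$ when $y_j+G(\l_j)\le-K$. We take $K$ larger than the number of core particles. Note that $q=\sum_j(1_{[s_j=-1]}-1_{[\s_j=-1]})\delta_{\l_j}$. So if $g_-\le g\le g_+$ on $I$, for constants $g_\pm$, then
\begin{equation}\label{sandwich}
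N_{t\k+g_--K}(I)-K\le q(I)\le N_{t\k+g_++K}(I)+K.
\end{equation}
Let $h:=T^{-1/4}$ and $|I|\le h$. Taking $g_\pm=\pm D$, and using \eqref{D1} and \eqref{D2}, we get $(q-t\k\nu)(I)\lesssim Dh+\sqrt{Th}$. By \eqref{dress2},
\begin{equation}\label{geq}
g=U(q-t\k\nu)-\gamma+O(1).
\end{equation}
So \eqref{pot} gives
\begin{equation}\label{osc}
\sup_Ig-\inf_Ig\lesssim DT^{-1/4}+T^{3/8}.
\end{equation}
Now use \eqref{sandwich} with $g_-=\inf_Ig$ and $g_+=\sup_Ig$. By \eqref{D2},
$$
r(I)\lesssim1+(DT^{-1/4}+T^{3/8})h+\sqrt{Dh}.
$$
Every interval is a union of $\lesssim1/h$ such pieces. Summing gives the bound.

\Step{3} \emph{Proof of $(2)$.}

\medskip
We have $q-t\k\nu=g\nu+\chi_t+r$. The left side has total mass zero, because $\s(F)=0$ and $\k\nu$ is odd. So \eqref{geq} and Lemma \ref{solve} give
$$
\|g-\D\chi_t\|_\infty\lesssim1+\|r\|.
$$
By \eqref{D1}, $\|\D\chi_t\|_\infty\lesssim T^{1/2}$. Starting from Step 1 and applying Step 2 three times, we obtain successively $D\lesssim T^{3/4}$, $D\lesssim T^{1/2}$, and $\|r\|\lesssim T^{3/8}$.

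\Step{4} \emph{Proof of $(3)$.}

\medskip
By (1), particles outside $\N$ satisfy
\begin{equation}\label{far}
s_j(z_j-\gamma)<-2R,
\end{equation}
which gives (F1). By \eqref{osc}, $g$ oscillates by $\lesssim T^{3/8}$ on intervals of length $h$. Applying \eqref{D2} on each of them, we see that $\lesssim T^{3/8}$ particles have $|z_j-\gamma|\le6L$. Each of these contributes $\lesssim1$ to the sum in (F2), and every other particle contributes at most $e^{-L}$. This proves (F2). Finally, by \eqref{D2} there is an outer particle with $\l_j\in[0,h]$ and $-R/5\le y_j+t\k(\l_j)+g(0)\le-R/10$. It has $-R/4\le z_j-\gamma<-L$, hence $s_j=1$. This is (F3).
\end{proof}

\section{Proof of Theorem \ref{decouple}}

Let $(\mathcal C,\omega)$ be given by Proposition \ref{approx}, and let $H:=T^{0.501}$.

\Def{Incoming cloud} The restriction $\eta$ of $\omega$ to
$$
\Omega_+:=\{(\l,y)\in\Omega:\l y<0,\ |y|>H\}.
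$$
A point of $\Omega_+$ has \emph{arrival time} $\vartheta:=-y/\k(\l)>0$.

\Def{Background} The pair $\xi:=(\mathcal C,\omega\setminus\eta)$. It is independent of $\eta$. We write $\Gamma(\xi,\eta)$ for $\Gamma(\mathcal C,\omega)$.

\subsection*{The past}
Put $Y^-(t):=\Phi_t(\Gamma(\xi,\varnothing))$. Suppose that $(\xi,\eta)$ is regular and $-T\le t\le0$. For a particle of $\eta$, the number $y_j+t\k(\l_j)$ has the sign of $y_j$ and modulus larger than $H$. By Proposition \ref{front}, this particle belongs neither to $F$ nor to $\N$. So $(F,\gamma,\N)$ is also a frame for $\Gamma(\xi,\varnothing)$, with the same data. Lemma \ref{local} and Proposition \ref{approx}(3) show that w.h.p.\ $|Y(t)-Y^-(t)|\le2e^{-L/4}$.

\subsection*{The future}
Let $\xi'$ be a copy of $\xi$ which is independent of $(\xi,\eta)$, and let $e'$ be the function of its core. We modify $\eta$ into a cloud $\eta'$ such that $\Gamma(\xi',\eta')$ imitates $\Gamma(\xi,\eta)$.

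\Def{Blocks} Let $B:=T^{0.94}$ and $t_k:=kB$. The blocks are the intervals $[t_k,t_{k+1})$ contained in $[T^{0.99},T]$. There are at most $T^{0.06}$ of them. We let $\mathcal E$ be the complement in $[0,T]$ of the union, over all blocks, of the intervals $[t_k+2T^{0.92},t_{k+1}-2T^{0.92}]$.

\Def{Buffers and bodies} The two \emph{buffers} and the \emph{body} of the block $k$ are
\begin{align*}
A_k^\pm&:=\{1\le\pm\l\le2,\ \ t_k\le\vartheta<t_k+T^{0.7}\},\\
B_k&:=\{T^{-0.39}<|\l|\le L,\ \ t_k+T^{0.7}\le\vartheta<t_{k+1}\}.
\end{align*}
These regions are disjoint. On them $cT^{0.6}\le|y|\le TL$, so they lie in $\Omega_+$. Each buffer has measure at least $cT^{0.7}$, and the particles of $A_k^\pm$ have sign $\pm1$.

\Def{Predicted crossings} Let $\eta^\circ$ be the part of $\eta$ outside all the buffers, and let
$$
\varphi_k:=t_k\k+\D\bigl(\E[\chi_{t_k}\mid\eta^\circ]\bigr).
$$
Let $F_k$ be the set of particles of $\xi$, core particles included, for which $\s_j(y_j+\varphi_k(\l_j))>0$. Put $q_k:=\sum_{j\in F_k}\s_j\delta_{\l_j}$. Define $F_k'$ and $q_k'$ in the same way from $\xi'$, with the same function $\varphi_k$.

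\medskip
The conditional expectation replaces the points in the background and in the buffers by their intensity. So $\varphi_k$ depends on a particle of a body only through its $\l$ and its block.

\Step{1} \emph{Construction of $\eta'$.}

\medskip
First we correct the charge. Let $n_k:=(q_k-q_k')(\Lambda)$ if this has modulus at most $T^{0.26}$, and $n_k:=0$ otherwise. Put $n_{k-1}:=0$ for the first block $k$. For every block, add $|n_k-n_{k-1}|$ independent points to the buffer $A_k^\pm$ whose sign is that of $n_k-n_{k-1}$. The points are distributed according to the normalized measure of the buffer. Let $\alpha_k:=\sum\s_j\delta_{\l_j}$, over the points added in the blocks up to and including $k$. Then $\alpha_k(\Lambda)=n_k$. At most $2T^{0.32}$ points are added in all.

Next we correct the fields. Let
\begin{equation}\label{shift}
u_k(\l,\s):=e(\l,\s)-e'(\l,\s)+U(q_k-q_k'-\alpha_k)(\l).
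\end{equation}
Consider a particle of $\eta$ in $B_k$, and let $u:=u_k(\l_j,\s_j)$. If $|u|>T^{0.33}$, leave the particle where it is. Otherwise keep $\l_j$, and apply to its arrival time the increasing homeomorphism of $[t_k+T^{0.7},t_{k+1}]$ which is the translation by $-u/\k(\l_j)$ on the \emph{middle interval} $[t_k+T^{0.92},t_{k+1}-T^{0.92}]$, and is affine on each of the two remaining intervals. It exists because $|u/\k(\l_j)|\le CT^{0.72}$. The new coordinate $y_j'$ satisfies $|y_j'-y_j|\le T^{0.33}$, and $y_j'=y_j+u$ if the arrival time was in the middle interval. The particles outside the bodies are not moved. The resulting cloud is $\eta'$.

\Step{2} \emph{Given $(\xi,\xi')$, the law of $\eta'$ is within $CT^{-0.03}$ of the law of $\eta$ in total variation.}

\medskip\noindent\emph{Proof.}
The numbers $n_k$ are functions of $(\xi,\xi',\eta^\circ)$, and given these variables the buffers carry independent Poisson processes. Adding $1$ to a Poisson variable of mean $\alpha$ changes its law by at most $\alpha^{-1/2}$. So the additions change the law of the cloud by at most $CT^{0.32-0.35}$.

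Now condition on $\xi,\xi'$, on the added points, on the particles of $\eta$ outside the bodies, and on $\l_j$ and the block of each particle in a body. This determines all the functions $u_k$. The arrival times of the particles in the bodies remain independent and uniform in their intervals. The homeomorphism changes the density of one of them by a factor $1+O(|u/\k|T^{-0.92})$, on a set of probability $O(T^{0.92}/B)$. So the relative entropy of its new law with respect to the old one is at most
$$
\frac{CT^{0.66}}{\k(\l_j)^2\,T^{0.92}B}.
$$
The intensity of the $\l_j$ in one body is at most $B|\k|\nu$. Hence the total relative entropy has expectation at most
$$
CT^{0.06}\,T^{0.66-0.92}\int_{|\l|>T^{-0.39}}\frac{d\nu}{|\k|}\le CT^{-0.2}\log T,
$$
by Lemma \ref{kappa}. Pinsker's inequality completes the proof.

\medskip
By Step 2, there is a Poisson process $\eta^*$ on $\Omega_+$, independent of $(\xi,\xi')$, such that $\eta^*=\eta'$ w.h.p. Put
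$$
Y^+(t):=\Phi_t(\Gamma(\xi',\eta^*)).
$$
This process is independent of $\xi$, hence of $Y^-$.

Fix $t\in[0,T]\setminus\mathcal E$, and let $k$ be its block.

\Step{3} \emph{The following hold w.h.p., uniformly in $t$:}
\begin{enumerate}[(a)]
\item \emph{$\eta'=\eta^*$, and both $(\xi,\eta)$ and $(\xi',\eta')$ are regular.}
\item \emph{No outer particle of $\xi$ or $\xi'$ has $|\l_j|\le T^{-0.485}$ and $|y_j+\varphi_k(\l_j)|\le T^{0.475}$.}
\item \emph{No particle of $\eta$ has $|\l_j|\le T^{-0.39}$ and $|y_j+t\k(\l_j)+\D\chi_t(\l_j)|\le3R$.}
\end{enumerate}

\medskip\noindent\emph{Proof.}
Part (a) holds because $(\xi',\eta^*)$ has the law of $(\xi,\eta)$. The function $\varphi_k$ is independent of $\xi$ and $\xi'$, so the expected number of particles in (b) is $O(T^{0.475-0.485})$. Adding one point to $\omega$ changes $\D\chi_t$ by $\lesssim1$. By the Mecke formula, the expected number of particles in (c) is therefore $O(RT^{-0.39})=O(T^{-0.01})$.

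\medskip
From now on we assume (a)--(c). Let $F,\gamma,\N,G$ be given by Proposition \ref{front} for the gas $\Gamma(\xi,\eta)$ at time $t$.

\Step{4} \emph{For every particle of $\xi$ or $\xi'$, the number $y_j+G(\l_j)$ has the sign of $y_j+\varphi_k(\l_j)$, and modulus at least $\frac12T^{0.475}$. In particular, the background particles in $F$ are exactly those of $F_k$, and $\N$ contains no background particle.}

\medskip\noindent\emph{Proof.}
The measure $\chi_{t_k}-\E[\chi_{t_k}\mid\eta^\circ]$ is the centered signed count of the points in the buffers of earlier blocks, and in the region $\{\l y<0,\ |y|\le\min(H,t_k|\k(\l)|)\}$. By \eqref{D1}, each buffer contributes $\lesssim T^{0.35}$ to its norm. The last region contributes $\lesssim H^{1/2}$: use \eqref{D1} on the interval where $t_k|\k|\le H$, and \eqref{D2} with $t=0$ outside it. The total is $\lesssim T^{0.41}$. Also $\|\chi_t-\chi_{t_k}\|\lesssim B^{1/2}=T^{0.47}$. By Proposition \ref{front}(2),
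\begin{equation}\label{predict}
\|\varphi_k-t_k\k\|_\infty\lesssim T^{1/2},\qquad \|G-\varphi_k-(t-t_k)\k\|_\infty\lesssim T^{0.47}.
\end{equation}

If $|\l_j|\le T^{-0.485}$, then $j$ is an outer particle and $(t-t_k)|\k(\l_j)|\le T^{0.455}$. The claim follows from (b) and \eqref{predict}. Suppose that $|\l_j|>T^{-0.485}$. A background particle has $|y_j|\le H$ or $\l_jy_j>0$. In both cases, for $s\ge T^{0.99}$, the number $y_j+s\k(\l_j)$ has the sign of $\l_j$ and modulus at least $cT^{0.505}$. The claim follows, because $G-t\k$ and $\varphi_k-t_k\k$ are $\lesssim T^{1/2}$. The last assertion follows from Proposition \ref{front}(1).

\Step{5} \emph{$n_k=(q_k-q_k')(\Lambda)$, and $u_k(\l_j,\s_j)\lesssim T^{0.32}$ for every particle of $\eta$.}

\medskip\noindent\emph{Proof.}
By the first bound in \eqref{predict}, no background particle with $|y_j|>H$ belongs to $F_k$. An outer background particle with $|y_j|\le H$ and $|\l_j|>T^{-0.485}$ belongs to $F_k$ exactly when $\l_jy_j<0$. By \eqref{D2}, $\lesssim T^{0.016}$ other background particles exist, counting the core. So $\|q_k-N_{H\mathrm{sgn}\l}\|\lesssim T^{0.016}$, and \eqref{D2} gives
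$$
\|q_k-H\,\mathrm{sgn}(\l)\nu\|\lesssim H^{1/2}.
$$
The same holds for $q_k'$, because $(\xi',\eta')$ is regular. Hence $\|q_k-q_k'\|\le T^{0.26}$, which is the first assertion. The second follows from \eqref{pot}, from $\|\alpha_k\|\le2T^{0.32}$, and from the bounds $e,e'\lesssim1$ at the particles of $\eta$, which are part of the regularity of the two pairs.

\Step{6} \emph{$|\Phi_t(\Gamma(\xi,\eta))-\Phi_t(\Gamma(\xi',\eta'))|\le e^{-R/4}$.}

\medskip\noindent\emph{Proof.}
Identify each particle of $\eta$ with its image in $\eta'$. Let $F'$ consist of the particles of $\eta$ which belong to $F$, the particles of $F_k'$, and the points added in the blocks up to $k$. By Step 4, the signed measure of $F'$ is
$$
q'=q-(q_k-q_k'-\alpha_k).
$$
By Step 5, $F'$ has charge zero and $\|Uq'-Uq\|_\infty\lesssim T^{0.32}$. Let $s_j',z_j'$ be the sides and fields in $\Gamma(\xi',\eta')$ relative to $F'$. We show that $(F',\gamma,\N)$ is a frame with the same data as $(F,\gamma,\N)$.

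For a particle of $\eta$ we have $s_j'=s_j$. Both gases are tame, so the truncation in the kernel of $U$ plays no role in \eqref{shift}, and
\begin{equation}\label{exact}
z_j'-z_j=y_j'-y_j-u_k(\l_j,\s_j).
\end{equation}

Let $j\in\N$. By Step 4, $j$ is a particle of $\eta$. By (c) and Proposition \ref{front}, $|\l_j|>T^{-0.39}$ and $y_j+t\k(\l_j)\lesssim T^{1/2}$. So its arrival time differs from $t$ by $\lesssim T^{0.89}$. Since $t\notin\mathcal E$, this arrival time lies in the middle interval of the block $k$. By Steps 1 and 5, the right side of \eqref{exact} vanishes. Thus the data on $\N$ agree, and (F2) and (F3) hold.

It remains to check (F1) for the three other kinds of particles.
\begin{enumerate}[$\circ$]
\item A particle of $\eta$ outside $\N$ has $|z_j'-z_j|\le2T^{0.33}$ by \eqref{exact}. Use \eqref{far}.
\item A particle of $\xi'$ has $z_j'-\gamma=y_j+G(\l_j)+O(T^{0.33})$. By Step 4 and the definition of $F_k'$, this number has the sign of $-s_j'$ and modulus larger than $R$.
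\item An added point has $1\le|\l_j|\le2$, and its arrival time satisfies $|\vartheta_j-t|\ge T^{0.92}$. It belongs to $F'$ exactly when $\vartheta_j<t$. Its field satisfies $z_j'-\gamma=(t-\vartheta_j)\k(\l_j)+O(T^{0.51})$. This again has the sign of $-s_j'$ and modulus larger than $R$.
\end{enumerate}
Now apply Lemma \ref{local}.

\medskip
By Steps 3 and 6 and Proposition \ref{approx}(3), w.h.p.\ $|Y(t)-Y^+(t)|\le2e^{-L/4}$, uniformly in $t\in[0,T]\setminus\mathcal E$. This proves Theorem \ref{decouple}.\hfill$\Box$

\section{The Bernoulli property}

\subsection*{Review of general theory}
Let $\mathcal A$ be a finite alphabet.

\Def{$\bar d$--distance} For probability measures $\pi,\pi'$ on $\mathcal A^n$, the number $\bar d(\pi,\pi')$ is the least expected proportion of coordinates which disagree, over all couplings of $\pi$ and $\pi'$.

\Def{Almost block independence} A stationary process whose $n$--blocks have law $\pi_n$ is almost block independent if
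$$
\lim_{n\to\infty}\ \lim_{k\to\infty}\bar d(\pi_{kn},\pi_n^{\otimes k})=0.
$$
The inner limit exists, because $k\mapsto k\,\bar d(\pi_{kn},\pi_n^{\otimes k})$ is superadditive.

\begin{thm}[Shields \cite{Sh}, Ornstein \cite{Or}]\label{orn}
An almost block independent stationary process with a finite alphabet is isomorphic to a Bernoulli shift. An automorphism whose $\s$--algebra is generated by an increasing sequence of Bernoulli factors is Bernoulli.
\end{thm}

\subsection*{Proof of Theorem \ref{main}}
It is enough to treat $S^\Delta$ for $\Delta>0$. For $m\ge1$, let $\mathcal P_m$ be the finite partition which records the position of both coordinates of $Y(i2^{-m}\Delta)$, for $0\le i<2^m$, relative to the points of $2^{-m}\Z\cap[-m,m]$. These partitions increase with $m$.

Their iterates under $S^\Delta$ together generate the $\s$--algebra. Indeed, they determine the continuous function $t\mapsto(a_{-1}(t),b_0(t))$. By \eqref{toda},
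$$
a_0^2=a_{-1}^2+\dot b_0,\qquad b_1=b_0+2\dot a_0/a_0,\qquad b_{-1}=b_0-2\dot a_{-1}/a_{-1},
$$
and continuing in both directions we recover all the coordinates.

Fix $m$, and let $\pi_n$ be the law of the $n$--blocks of the process $(\mathcal P_m,S^\Delta)$. Apply Theorem \ref{decouple} with $T=n\Delta$. Each coordinate of $Y(t)$ lies within $\delta$ of a given point with probability $O(\delta^{\min(\theta,1)})$. So the symbols read from $Y^-$ on $[-T,0)$, and from $Y^+$ on $[0,T)$, disagree with the true symbols in an expected proportion $O(n^{-c})$ of the places. The two words read from $Y^-$ and $Y^+$ are independent, and the law of each is within $O(n^{-c})$ of $\pi_n$. Therefore
$$
\bar d(\pi_{2n},\pi_n\otimes\pi_n)\le C_mn^{-c}.
$$
Taking tensor powers does not increase $\bar d$. By the triangle inequality,
$$
\bar d\bigl(\pi_{2^kn},\pi_n^{\otimes2^k}\bigr)\le\sum_{i<k}\bar d\bigl(\pi_{2^{i+1}n},\pi_{2^in}\otimes\pi_{2^in}\bigr)\le\frac{C_mn^{-c}}{1-2^{-c}}
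$$
for all $k$. So $(\mathcal P_m,S^\Delta)$ is almost block independent for every $m$. By Theorem \ref{orn}, $S^\Delta$ is Bernoulli.\hfill$\Box$

\end{document}
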